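\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title[Stationary sets through prescribed surfaces]{Anisotropic stationary sets through prescribed surfaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

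\begin{abstract}
We construct inner-product norms on $\bigwedge^d\R^n$, for $2\le d\le n-2$ and $n\ge5$, such that every closed $d$--dimensional $C^1$ submanifold of $\R^n$ is contained in a closed rectifiable set that is stationary for the associated anisotropic energy. More generally, the first variation of the set can be any vector measure on the submanifold. In $\R^4$ the same holds for surfaces whose tangent planes avoid an arbitrarily small neighborhood of two circles in the Grassmannian. We deduce that Menne's theorems on second-order rectifiability and locality of the mean curvature, and Brakke's perpendicularity theorem, fail for uniformly convex real-analytic integrands whenever $2\le d\le n-2$. We also show that the rank part of the atomic condition can fail for these integrands in codimension two, the case left open by Jakimiuk, Kolasi\'nski and Le\'sniak, and that the Michael--Simon inequality fails with it.
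\end{abstract}

\maketitle

\section{Introduction}

A norm on $\bigwedge^d\R^n$ determines an anisotropic area for $d$--dimensional surfaces. Let $\Psi$ be such a norm, of class $C^1$ away from the origin. For $T\in\Gr(d,n)$, let $\xi_T$ be a unit simple $d$--vector spanning $T$. The energy of a countably $d$--rectifiable set $S\subset\R^n$ is
$$F_\Psi(S)=\int_S\Psi(\xi_{T_xS})\ud\cH^d(x).$$
If $S$ has locally finite measure, its \emph{first variation} along $X\in C^1_c(\R^n,\R^n)$ is
\begin{equation}\label{eq:first-variation}
\delta_\Psi S(X)=\int_S B_\Psi(T_xS):DX(x)\ud\cH^d(x),
\end{equation}
where $B_\Psi(T)$ is an $n\times n$ matrix whose definition we recall in Section~\ref{sec:prelim}. The same formula defines $\delta_\Psi V$ for a varifold $V$, and $S$ is an integral varifold of multiplicity one. We call $S$ \emph{stationary} if $\delta_\Psi S=0$. When $\delta_\Psi S$ is a Radon measure, the \emph{mean curvature} of $S$ is the density of $-\delta_\Psi S$ with respect to $\cH^d$ on $S$.

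In this paper we ask how much the first variation says about the geometry of $S$. For the area, it determines the curvature almost everywhere.

\begin{thm}[{\cite[5.8]{Brakke}, \cite{Menne}}]\label{thm:menne}
Let $V$ be an integral $d$--varifold whose first variation with respect to area is a Radon measure. Then its mean curvature is perpendicular to its tangent plane $\|V\|$--almost everywhere. Moreover, countably many $d$--dimensional $C^2$ submanifolds cover $\|V\|$--almost all of $\R^n$, and on each of them the mean curvature of $V$ agrees $\|V\|$--almost everywhere with the classical one.
\end{thm}

The proofs rely on the monotonicity formula, which is not available for anisotropic energies, and extending Theorem~\ref{thm:menne} to uniformly convex integrands has been an open problem. Kolasi\'nski and Santilli \cite{KS} obtained perpendicularity and locality theorems in codimension one, for a class of varifolds with bounded anisotropic mean curvature. In general codimension, the known structure theory is based on the atomic condition of De Philippis, De Rosa and Ghiraldin \cite{DPDRG} and on its variants. For instance, an Allard regularity theorem was recently proved under a quantitative form of this condition \cite{DRFT}.

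\begin{defn}
The integrand $\Psi$ satisfies the \emph{rank condition} (AC1) if $\int B_\Psi(T)\ud\lambda(T)$ has rank at least $d$ for every probability measure $\lambda$ on $\Gr(d,n)$. It satisfies the \emph{atomic condition} if, in addition, the rank equals $d$ only when $\lambda$ is a Dirac mass.
\end{defn}

The atomic condition is equivalent to strict convexity in codimension one \cite[Theorem 1.3]{DPDRG}, and it implies strict polyconvexity in every codimension \cite{DRLY}. Jakimiuk, Kolasi\'nski and Le\'sniak showed that the converse is false.

\begin{thm}[\cite{JKL}]\label{thm:JKL}
If $d\ge2$ and $n-d\ge3$, there is an inner-product norm on $\bigwedge^d\R^n$ that violates (AC1).
\end{thm}

They left the case $n-d=2$ open. Theorem~\ref{thm:JKL} gives stationary varifolds whose tangent planes are diffuse, so it does not decide what happens to integral varifolds. Irregular examples of the latter have been sought by convex integration. The maps of M\"uller and \v{S}ver\'ak \cite{MSv} and of Sz\'ekelyhidi \cite{Sz} are critical for outer variations, but the configurations behind them cannot be used for stationary graphs of polyconvex energies \cite{DLDPKT}. The degenerate stationary points with multiplicity of Hirsch and Tione \cite{HT} require an integrand that takes negative values.

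\subsection{Constructing stationary sets through a prescribed surface}
Our main theorem shows that, for suitable inner-product norms, the first variation places no restriction at all on a $C^1$ piece of the set. These norms are uniformly convex and real-analytic, so they are elliptic in the sense of \cite[5.1.2]{Federer}.

When $n=4$, we identify $\R^4$ with the space of $2\times2$ matrices, and call a $2$--plane \emph{null} if the determinant vanishes identically on it. The null planes form two circles in $\Gr(2,4)$.

\begin{thm}\label{thm:main}
Let $2\le d\le n-2$. If $n\ge5$, let $\cK=\Gr(d,n)$. If $n=4$, let $\cK\subset\Gr(2,4)$ be any compact set containing no null plane. There is an inner-product norm $\Psi$ on $\bigwedge^d\R^n$ with the following property.

Let $\Sigma\subset\R^n$ be a compact $d$--dimensional $C^1$ submanifold without boundary whose tangent planes lie in $\cK$, and let $\mu$ be a finite $\R^n$--valued Borel measure on $\Sigma$. Then there is a closed, countably $d$--rectifiable set $S\supset\Sigma$ such that:
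\begin{itemize}
\item $\delta_\Psi S(X)=\int X\cdot\mathrm{d}\mu$ for all $X\in C^1_c(\R^n,\R^n)$. In particular, $S$ is stationary if $\mu=0$.
\item Up to an $\cH^d$--null set, $S\setminus\Sigma$ is a countable union of flat $d$--cubes.
\item $S$ lies within bounded distance of a line, and $\sup_{R\ge1}R^{-1}\cH^d(S\cap B_R)<\infty$.
\end{itemize}
\end{thm}

We give two applications of the construction.

\subsection{Failure of second-order rectifiability, perpendicularity and locality}
The first application is that no part of Theorem~\ref{thm:menne} extends to all uniformly convex integrands, even for closed sets with multiplicity one.

\begin{thm}\label{thm:failure}
Let $2\le d\le n-2$. There is an inner-product norm $\Psi$ on $\bigwedge^d\R^n$ for which there exist closed, countably $d$--rectifiable sets $S_1,S_2,S_3$ of locally finite measure with the following properties.
\begin{enumerate}
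\item $S_1$ is stationary, and it has a subset of positive measure that meets every $d$--dimensional $C^{1,\alpha}$ submanifold, for every $\alpha>0$, in an $\cH^d$--null set.
\item $\delta_\Psi S_2$ is absolutely continuous with respect to $\cH^d$ on $S_2$. The mean curvature of $S_2$ is bounded, and it is nonzero and tangent to $S_2$ on a set of positive measure.
\item $S_3$ is stationary and contains a round $d$--sphere, although the mean curvature of that sphere is nonzero on a set of positive measure.
\end{enumerate}
\end{thm}

Since $S_1$ has density one almost everywhere, part (1) also shows that Allard's regularity theorem \cite{Allard} fails for $\Psi$.

\subsection{The rank condition and the Michael--Simon inequality in codimension two}
The second application concerns the anisotropic version of the Michael--Simon inequality \cite{MS}:
\begin{equation}\label{eq:MS}
\|V\|(\R^n)^{\frac{d-1}{d}}\le C\,\|\delta_\Psi V\|(\R^n)
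\end{equation}
for rectifiable $d$--varifolds of finite mass and density at least one. De Philippis and Pigati \cite{DPP} proved it for surfaces in $\R^3$ and integrands close to the area. Firester and Tsiamis \cite{FT} proved it near the area in all dimensions, and for all convex even integrands in codimension one. De Philippis, Gennaioli, Pigati and Rindler \cite{DPGPR} proved it for every integrand satisfying (AC1). We show that convexity alone is insufficient as soon as the codimension is two.

\begin{thm}\label{thm:two-points}
Let $2\le d\le n-2$. There are an inner-product norm $\Psi$ on $\bigwedge^d\R^n$ and vectors $e,f\in\R^n$ with $f\cdot e>0$ such that:
\begin{enumerate}
\item $\int B_\Psi\ud\lambda$ has rank one for some probability measure $\lambda$, so (AC1) fails.
\item For all $R,\epsilon>0$, the $\epsilon$--neighborhood of the segment $[0,Re]$ contains a compact, countably $d$--rectifiable set $S$ with
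$$\delta_\Psi S(X)=f\cdot\big(X(Re)-X(0)\big),\qquad F_\Psi(S)=\frac{R}{d}\,f\cdot e.$$
In particular, \eqref{eq:MS} fails for every $C$.
\end{enumerate}
\end{thm}

\begin{remark}
A single norm can be used in Theorems~\ref{thm:main}, \ref{thm:failure} and \ref{thm:two-points}. Since it violates (AC1), our results do not decide whether Theorem~\ref{thm:menne} extends to integrands satisfying the atomic condition.
\end{remark}

\subsection*{Outline of paper}
Section~\ref{sec:prelim} introduces networks, which are countable families of segments carrying forces. In Section~\ref{sec:construct} we show that the first variation of any network is the first variation of a union of flat cubes, and we use networks to balance a given submanifold. In Section~\ref{sec:norms} we find norms for which enough networks exist, and we prove the three theorems.

\section{Preliminaries}\label{sec:prelim}

Throughout, $2\le d\le n-2$. We write $A:L=\sum_{i,j}A_{ij}L_{ij}$ and $f\otimes e=fe^{\mathsf T}$, so that $(f\otimes e):L=f\cdot Le$. A matrix $L$ acts on $\bigwedge^d\R^n$ by
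$$\hat L(v_1\wedge\dots\wedge v_d)=\sum_i v_1\wedge\dots\wedge Lv_i\wedge\dots\wedge v_d.$$
The matrix in \eqref{eq:first-variation} is defined by
\begin{equation}\label{eq:B}
B_\Psi(T):L=D\Psi(\xi_T)[\hat L\xi_T]\qquad\text{for all }L.
\end{equation}
It depends continuously on $T$. Taking $L=\id$ gives $\tr B_\Psi(T)=d\,\Psi(\xi_T)>0$. Taking $L=f\otimes v$ with $v\perp T$ shows that $B_\Psi(T)$ vanishes on $T^\perp$. Hence, by the divergence theorem, the first variation of a flat $d$--cube is a finite measure on its relative boundary. For bounded sets of finite measure, we use \eqref{eq:first-variation} for all $X\in C^1(\R^n,\R^n)$. In particular,
\begin{equation}\label{eq:virial}
\delta_\Psi S(\id)=d\,F_\Psi(S).
\end{equation}

Let $\cC_\Psi$ be the cone of finite sums $\sum a_iB_\Psi(T_i)$ with $a_i\ge0$. By compactness of $\Gr(d,n)$, there is a constant $C_\Psi$ such that $|A|\le C_\Psi\tr A$ for all $A\in\cC_\Psi$.

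\begin{defn}
A pair $(e,f)\in\R^n\times\R^n$ is \emph{admissible} if $f\otimes e$ lies in the interior of $\cC_\Psi$ in $\R^{n\times n}$. Two nonempty open convex cones $E,\Phi\subset\R^n$ are \emph{admissible cones} if every pair in $E\times\Phi$ is admissible.
\end{defn}

The set of admissible pairs is open, and it is invariant under $(e,f)\mapsto(se,tf)$ when $st>0$. So every admissible pair lies in a product of admissible cones, and $-E,-\Phi$ are admissible whenever $E,\Phi$ are. Every admissible pair satisfies $0<|f||e|\le C_\Psi\,f\cdot e$.

\begin{defn}
A \emph{strand} is a triple $(a,b,f)$ such that $(b-a,f)$ is admissible. We think of it as the segment $[a,b]$ carrying the force $f$. A \emph{network} $\cN$ is a countable family of strands $(a_j,b_j,f_j)$, contained in a bounded set, whose \emph{weight}
$$w(\cN)=\sum_j f_j\cdot(b_j-a_j)$$
is finite. Its first variation is
$$\delta\cN(X)=\sum_j f_j\cdot\big(X(b_j)-X(a_j)\big),\qquad X\in C^1(\R^n,\R^n).$$
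\end{defn}

Note that $w(\cN)=\delta\cN(\id)$. If $\cN$ lies in a bounded convex set $O$, the last series converges absolutely and
\begin{equation}\label{eq:network-bound}
|\delta\cN(X)|\le C_\Psi\,w(\cN)\sup_O|DX|.
\end{equation}
We write $\supp\cN$ for the closure of the union of the segments. We say that $\cN$ \emph{accumulates only at} a compact set $Y$ if every neighborhood of $Y$ contains all but finitely many of the segments. In that case $\supp\cN\setminus Y$ is covered by countably many segments, so it is $\cH^d$--null.

\section{Constructing sets with prescribed first variation}\label{sec:construct}

In this section $\Psi$ is fixed, and we prove the following two results.

\begin{prop}\label{prop:cubes}
Let $\cN$ be a network, let $\epsilon>0$, and let $N\subset\R^n$ be a Lebesgue-null Borel set. The $\epsilon$--neighborhood of $\supp\cN$ contains a countable union $W$ of flat $d$--cubes such that
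$$\delta_\Psi W=\delta\cN,\qquad d\,F_\Psi(W)=w(\cN),$$
and the sets $W\cap N$ and $\overline W\setminus(W\cup\supp\cN)$ are $\cH^d$--null.
\end{prop}

\begin{prop}\label{prop:surface}
Let $\Sigma$ be a compact $d$--dimensional $C^1$ submanifold without boundary. Suppose that for every $x\in\Sigma$ there is an admissible pair $(e,f)$ with $e\in T_x\Sigma$. Then for every finite $\R^n$--valued Borel measure $\mu$ on $\Sigma$ there is a set $S$ as in Theorem~\ref{thm:main}.
\end{prop}

To prove Proposition~\ref{prop:cubes}, we write the matrix $f\otimes e$ of a strand as $\sum a_iB_\Psi(T_i)$, and we replace part of the strand by many small cubes parallel to the planes $T_i$. Families of parallel flat pieces are also used in \cite{DRLY} to construct currents with a prescribed distribution of tangent planes, whose existence goes back to \cite{BI}. Here the error to be corrected is the force on the boundaries of the cubes. This force is small only in a weak sense. We cancel it exactly by splitting the rest of the strand into branches that lead to those boundaries. The branches are again strands, so the process can be iterated, as in convex integration.

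\subsection{Constructing networks}
We begin with a dyadic tree of the kind used in branched transport \cite{Xia}.

\begin{lemma}\label{lem:fan}
Let $E,\Phi$ be admissible cones, let $p\in\R^n$, and let $Y$ be a nonempty compact set with $Y-p\subset E$. Let $\nu$ be a finite $\R^n$--valued measure on $Y$ such that $\nu(Z)\in\Phi\cup\{0\}$ for every Borel set $Z$. Then there is a network $\cN$ in $\conv(Y\cup\{p\})$, accumulating only at $\supp\nu$, such that
$$\delta\cN(X)=\int\big(X(y)-X(p)\big)\cdot\mathrm{d}\nu(y).$$
If instead $p-Y\subset E$, the same holds with $X(p)-X(y)$ in the integral.
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that $E$ contains the closed $\eta$--neighborhood of $Y-p$. Let $\mathcal P_0=\{Y\}$. For $k\ge1$, let $\mathcal P_k$ be a finite Borel partition of $Y$ that refines $\mathcal P_{k-1}$ and consists of nonempty sets of diameter at most $2^{-k-1}\eta$. For $Z\in\mathcal P_k$, pick $y_Z\in Z$ and set
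$$x_Z=p+(1-2^{-k})(y_Z-p).$$
If $k\ge1$ and $Z'\in\mathcal P_{k-1}$ contains $Z$, then
$$x_Z-x_{Z'}=2^{-k}(y_Z-p)+(1-2^{1-k})(y_Z-y_{Z'}).$$
The last term vanishes for $k=1$ and has length at most $2^{-k}\eta$ for $k\ge2$. Thus $x_Z-x_{Z'}\in E$.

Let $\cN$ consist of the strands $(x_{Z'},x_Z,\nu(Z))$ with $\nu(Z)\ne0$. Those of level $k$ lie within distance $O(2^{-k})$ of $\supp\nu$ and have total weight $O(2^{-k})$. The first variations of the levels up to $k$ add up to
$$\sum_{Z\in\mathcal P_k}\nu(Z)\cdot\big(X(x_Z)-X(p)\big),$$
which converges to the required integral. The last assertion follows by using $-E$, $-\Phi$ and $-\nu$.
\end{proof}

Two such trees let a strand absorb a small measure of arbitrary direction.

\begin{lemma}\label{lem:absorb}
Let $E,\Phi$ be admissible cones, and let $Y$ be a nonempty compact set with $Y-p\subset E$ and $q-Y\subset E$. Let $\mu$ be a finite $\R^n$--valued measure on $Y$. Suppose that $\Phi$ contains the closed ball with center $f$ and radius $|\mu|(Y)$. Then there is a network $\cN$ in $\conv(Y\cup\{p,q\})$, accumulating only at $\supp\mu$, such that
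$$\delta\cN(X)+\int X\cdot\mathrm{d}\mu=\big(f+\mu(Y)\big)\cdot X(q)-f\cdot X(p).$$
\end{lemma}

\begin{proof}
If $\mu=0$, use the strand $(p,q,f)$. Otherwise, let $\lambda=|\mu|/|\mu|(Y)$. Since $|\mu(Z)|\le\lambda(Z)|\mu|(Y)$, both $f\lambda$ and $f\lambda+\mu$ take values in $\Phi\cup\{0\}$. Apply the first part of Lemma~\ref{lem:fan} to $p$ and $f\lambda$, apply the second part to $q$ and $f\lambda+\mu$, and take the union of the two networks.
\end{proof}

The first variation of a $C^1$ submanifold need not be a measure. We will handle it with the next lemma.

\begin{lemma}\label{lem:arcs}
Let $E,\Phi$ be admissible cones, let $I\subset\R^d$ be a compact cube, and let $1\le i\le d$. Suppose that $g\in C^1(I,\R^n)$ satisfies $\partial_ig\in E$ on $I$, and that $\varphi\colon I\to\Phi$ is continuous. Then there is a network $\cN$, accumulating only at $g(I)$, such that
\begin{equation}\label{eq:arcs}
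\delta\cN(X)=\int_I\varphi\cdot\partial_i(X\circ g)\ud u.
\end{equation}
\end{lemma}

\begin{proof}
We may take $i=d$. First consider a constant $f\in\Phi$ on a box $R=R'\times[s,t]\subset I$. Then
$$\int_Rf\cdot\partial_d(X\circ g)\ud u=\int_{R'}f\cdot\big(X(g(u',t))-X(g(u',s))\big)\ud u'.$$
Let $m=(s+t)/2$. Since $E$ is a convex cone, the vectors $g(u',t)-g(u',m)$ and $g(u',m)-g(u',s)$, for $u'\in R'$, form a compact subset of $E$. Divide $R'$ into small boxes $R''$, and for each of them put $p=g(u'_0,m)$ for some $u_0'\in R''$. If the boxes are small enough, then
$$g(R''\times\{t\})-p\subset E,\qquad p-g(R''\times\{s\})\subset E.$$
Apply Lemma~\ref{lem:fan} to the images of the measure $f\ud u'$ on these two faces. The union of the resulting networks has first variation $\int_Rf\cdot\partial_d(X\circ g)\ud u$. It lies in $\conv g(R)$ and accumulates only at $g(R)$. Taking $X=\id$ shows that its weight is at most $|f|\,|R|\sup|\partial_dg|$.

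For general $\varphi$, choose $f_0\in\Phi$ so small that $\varphi-f_0$ takes values in $\Phi$. For $k\ge0$, let $\varphi_k$ be a step function on a grid of mesh at most $2^{-k}$ with
$$|\varphi_k-(\varphi-2^{-k}f_0)|\le2^{-k}\eta.$$
Then $|\varphi_k-\varphi_{k-1}-2^{-k}f_0|\le3\cdot2^{-k}\eta$. If $\eta$ is small, every term of the series
$$\varphi=\varphi_0+\sum_{k\ge1}(\varphi_k-\varphi_{k-1})$$
is therefore a step function with values in $\Phi$, and the $k$th term is $O(2^{-k})$. Apply the first paragraph to each box of each term. The weights are summable, and the networks of the $k$th term lie within distance $O(2^{-k})$ of $g(I)$. Their union satisfies \eqref{eq:arcs}.
\end{proof}

\subsection{Replacing part of a strand by cubes}
The following lemma is the main step. The factor $\frac{11}{12}$ in it does not depend on how close the strand is to being inadmissible.

\begin{lemma}\label{lem:step}
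Let $(a,b,f)$ be a strand, let $O\supset[a,b]$ be a bounded open convex set, and let $N$ be a Lebesgue-null Borel set. There are a finite union $P\subset O$ of closed $d$--cubes and a network $\cN$ in $O$ such that
\begin{equation}\label{eq:step}
\delta_\Psi P(X)+\delta\cN(X)=f\cdot\big(X(b)-X(a)\big),\qquad w(\cN)\le\tfrac{11}{12}\,f\cdot(b-a),
\end{equation}
and the sets $P\cap N$ and $\supp\cN$ are $\cH^d$--null.
\end{lemma}

\begin{proof}
Choose orthonormal coordinates $(y,t)\in\R^{n-1}\times\R$ in which $a=(0,-\ell)$ and $b=(0,2\ell)$, and let $e=(0,1)$. Choose admissible cones $E\ni e$ and $\Phi\ni f$, and $\rho>0$ with $\overline B(f,\rho)\subset\Phi$. Let $K\subset\R^{n-1}$ be a closed cube centered at $0$, so small that $R'=K\times[-\ell/2,3\ell/2]$ satisfies
$$R'\subset O,\qquad R'-a\subset E,\qquad b-R'\subset E.$$
Let $R=K\times[0,\ell]$. Fix a smooth function $\chi$, compactly supported in the interior of $R$, with
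$$0\le\chi\le\frac1{2|K|},\qquad\int\chi>\frac\ell4.$$
We will choose parameters $r$, $m$, $J$ and $M$, in this order.

\emph{Step 1: the cubes.} Write $f\otimes e=\sum_ia_iB_\Psi(T_i)$, a finite sum with $a_i>0$ and distinct planes $T_i$. For $r>0$, let $Q_i\subset T_i$ be a $d$--cube centered at $0$ with $\cH^d(Q_i)=a_ir^d$, and let $u_i$ be the uniform probability measure on $Q_i$. Let $\mu_*$ be the finite measure representing $r^{-d}\sum_i\delta_\Psi Q_i$. Integrating by parts in \eqref{eq:first-variation} gives
$$\chi*\mu_*=-\sum_ia_iB_\Psi(T_i)(\nabla\chi*u_i).$$
As $r\to0$, this converges uniformly to $-(f\otimes e)\nabla\chi=-(\partial_t\chi)f$. Fix $r$ such that each $\supp\chi+Q_i$ lies in the interior of $R$ and
\begin{equation}\label{eq:r}
\ell\,|K|\,\sup\big|\chi*\mu_*+(\partial_t\chi)f\big|\le\frac\rho8.
\end{equation}

\emph{Step 2: the cells.} Let $\tau=\ell/(2m)$, and divide $K$ into $J$ congruent half-open cubes $K_c$. For $0\le j\le2m+1$, let
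$$Z_{c,j}=K_c\times[(j-1)\tau,j\tau),$$
and let $p_{c,j}\in R'$ be the center of $Z_{c,j}$. The cells with $1\le j\le 2m$ are disjoint and cover the interior of $R$. Given a vector measure $\mu$ on the interior of $R$, define
\begin{equation}\label{eq:forces}
f_{c,1}=f_{c,2}=\frac f{2J},\qquad f_{c,j+2}=f_{c,j}+\mu(Z_{c,j})\quad(1\le j\le2m).
\end{equation}
Let $\chi_c(t)=J\int_{K_c}\chi(y,t)\ud y$. Then $0\le\chi_c\le\frac12$, and $\chi_c'$ and $\chi_c''$ are bounded independently of $J$ and $c$. We claim that if $m$ is large, then for every $J$ the measure $\mu=(\chi*\mu_*)\ud x$ satisfies
\begin{equation}\label{eq:close}
\big|2Jf_{c,j}-\big(1-\chi_c((j-1)\tau)\big)f\big|<\frac\rho4\qquad(1\le j\le2m+2).
\end{equation}
Indeed, the integrals of $\chi_c'$ over two adjacent intervals of length $\tau$ differ by $O(\tau^2)$, and $\chi_c(0)=0$. Therefore
$$2\sum_{\substack{1\le i<j\\ i\equiv j\ (\mathrm{mod}\ 2)}}\int_{(i-1)\tau}^{i\tau}\chi_c'\ud t=\chi_c((j-1)\tau)+O(\tau),$$
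uniformly in $J$, $c$ and $j$. The sum has at most $m$ terms, and each cell has volume $\tau|K|/J$. By \eqref{eq:r}, the left side of \eqref{eq:close} is at most $\rho/8+O(\tau)$, which proves the claim. We take $m$ so large that also
\begin{equation}\label{eq:small}
2J\int_{Z_{c,j}}\chi*|\mu_*|\ud x\le\tau\,|\mu_*|(\R^n)<\frac\rho4.
\end{equation}
Next we take $J$ so large that
\begin{equation}\label{eq:room}
\overline{Z_{c,j}}-p_{c,j-1}\subset E,\qquad p_{c,j+1}-\overline{Z_{c,j}}\subset E\qquad(1\le j\le2m).
\end{equation}
This is possible because these vectors have $t$--component at least $\tau/2$, while their $y$--components tend to zero as $J\to\infty$.

\emph{Step 3: discretization.} For an integer $M\ge1$, let $\sigma_1,\dots,\sigma_M$ be the homotheties of ratio $1/M$ that map $[a,b]$ onto its $M$ consecutive subsegments. Since $d\ge2$, we have $r^dM^{1-d}\to0$. So there are finite sets $A_M\subset\{\chi>0\}$ such that
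$$\chi_M:=r^dM^{1-d}\sum_{z\in A_M}\delta_z\ \rightharpoonup\ \chi\ud x\qquad\text{as }M\to\infty.$$
After moving the points slightly, we may assume that $z-z'\notin T_i$ for distinct $z,z'\in A_M$ and all $i$. By Fubini's theorem, we may also assume that each $\sigma_k(Q_i+z)\cap N$ is $\cH^d$--null. The cubes $Q_i+z$, with $z\in A_M$, then meet each other in $\cH^d$--null sets. If $P_0$ is their union, $M^{1-d}\delta_\Psi P_0$ is represented by the measure $\mu_M=\chi_M*\mu_*$.

For each cell $Z$ and each $x$, we have $\chi_M(Z-x)\to\int_{Z-x}\chi$, because $\partial Z$ is Lebesgue-null. By dominated convergence,
$$\mu_M(Z)\to\int_Z\chi*\mu_*\ud x,\qquad|\mu_M|(Z)\le(\chi_M*|\mu_*|)(Z)\to\int_Z\chi*|\mu_*|\ud x.$$
The inequalities \eqref{eq:close} and \eqref{eq:small} are strict, and there are finitely many cells. We can thus fix $M$ so large that $\mu=\mu_M$ satisfies \eqref{eq:close}, that $2J|\mu_M|(Z_{c,j})<\rho/4$ for all cells, and that $\chi_M(\R^n)>\ell/4$. From now on, $f_{c,j}$ is defined by \eqref{eq:forces} with $\mu=\mu_M$.

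\emph{Step 4: the network.} The cone $\Phi$ contains $\overline B(sf,\rho/2)$ for every $s\ge\frac12$. By Step 3, it therefore contains every $f_{c,j}$, and for $j\le 2m$ it contains the closed ball with center $f_{c,j}$ and radius $|\mu_M|(Z_{c,j})$. By \eqref{eq:room} and Lemma~\ref{lem:absorb}, there are networks $\cN_{c,j}$ in $R'$, for $1\le j\le 2m$, with
$$\delta\cN_{c,j}(X)+\int_{Z_{c,j}}X\cdot\mathrm{d}\mu_M=f_{c,j+2}\cdot X(p_{c,j+1})-f_{c,j}\cdot X(p_{c,j-1}).$$
Let $\cN_0$ consist of these networks and, for every $c$, of the strands
$$(a,p_{c,j-1},f_{c,j})\quad(j=1,2),\qquad(p_{c,j-1},b,f_{c,j})\quad(j=2m+1,2m+2).$$
When we add the first variations, all terms at the points $p_{c,j}$ cancel. The forces of the strands at $a$ add up to $f$. Those at $b$ add up to $f+\mu_M(\R^n)=f$, since a first variation vanishes on constant fields. Hence
\begin{equation}\label{eq:before-scaling}
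M^{1-d}\delta_\Psi P_0(X)+\delta\cN_0(X)=f\cdot\big(X(b)-X(a)\big).
\end{equation}
For $X=\id$, the first term equals $\chi_M(\R^n)\,f\cdot e$, which exceeds $\frac1{12}f\cdot(b-a)$. So $w(\cN_0)\le\frac{11}{12}f\cdot(b-a)$. The network $\cN_0$ accumulates only at the relative boundaries of the cubes, so its support is $\cH^d$--null.

\emph{Step 5: rescaling.} Let $P=\bigcup_k\sigma_k(P_0)$. Let $\cN$ be the union of the images of $\cN_0$ under the maps $\sigma_k$, with the forces unchanged. The centers of these homotheties lie on $[a,b]$, so they map $O$ into itself. The boxes $\sigma_k(R)$ are disjoint, and
$$\delta_\Psi\big(\sigma_k(P_0)\big)(X)=M^{1-d}\delta_\Psi P_0(X\circ\sigma_k).$$
Apply \eqref{eq:before-scaling} to each field $X\circ\sigma_k$ and sum over $k$. The right sides telescope, and we obtain the identity in \eqref{eq:step}. Finally, $w(\cN)=w(\cN_0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cubes}}
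We define generations $\cN^0=\cN,\cN^1,\dots$ of strands inductively. Given $\cN^k$, assign to each of its strands $s$ a radius $\epsilon_s>0$, and let $O_s$ be the open $\epsilon_s$--neighborhood of the segment of $s$. We choose the radii so small that
\begin{equation}\label{eq:radii}
\sum_{s\in\cN^k}\epsilon_s\le\epsilon,\qquad\sum_{s\in\cN^k}\cH^d_\infty(\overline{O_s})\le2^{-k},
\end{equation}
where $\cH^d_\infty$ denotes Hausdorff content. This is possible because $d\ge2$. If $k\ge1$, we also require $O_s\subset O_{s'}$, where $s'$ is the strand from which $s$ was produced.

Apply Lemma~\ref{lem:step} to the strands $s\in\cN^k$ one after another, with $O=O_s$. At each application, take as the null set the union of $N$ and the countably many cubes constructed so far. We obtain sets $P_s$ and networks $\cN_s$. Put
$$P^k=\bigcup_{s\in\cN^k}P_s,\qquad\cN^{k+1}=\bigcup_{s\in\cN^k}\cN_s,\qquad W=\bigcup_{k\ge0}P^k.$$
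The sets $P_s$ meet each other and $N$ in $\cH^d$--null sets, and they lie in the $\epsilon$--neighborhood of $\supp\cN$. By \eqref{eq:step} and \eqref{eq:virial},
$$w(\cN^k)\le\big(\tfrac{11}{12}\big)^kw(\cN),\qquad d\,F_\Psi(P^k)=w(\cN^k)-w(\cN^{k+1}).$$
Thus $d\,F_\Psi(W)=w(\cN)$, and in particular $\cH^d(W)<\infty$. We also have $\delta_\Psi P^k=\delta\cN^k-\delta\cN^{k+1}$, and $\delta\cN^k(X)\to0$ by \eqref{eq:network-bound}. Summing over $k$ gives $\delta_\Psi W=\delta\cN$.

It remains to study $\overline W$. Let $W_s\subset O_s$ be the union of the cubes produced from $s$ and its descendants. Suppose that $x\in\overline W$ lies neither in $W$, nor in $\supp\cN$, nor in any of the $\cH^d$--null sets $\supp\cN_s$. Since the radii are summable, some neighborhood of $x$ meets only finitely many sets $O_s$ with $s\in\cN^0$. So $x\in\overline{W_s}$ for one of these strands. Since $x$ is outside the closed set $P_s\cup\supp\cN_s$, the same reasoning gives $s'\in\cN_s$ with $x\in\overline{W_{s'}}$. Continuing, we find that
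$$x\in\bigcap_{k\ge0}\bigcup_{s\in\cN^k}\overline{O_s}.$$
This set is $\cH^d$--null by \eqref{eq:radii}. \qed

\subsection{Proof of Proposition~\ref{prop:surface}}
Let $x\in\Sigma$, and choose admissible cones $E,\Phi$ such that $E$ meets $T_x\Sigma$. Since $E$ is open, it contains a basis of $T_x\Sigma$. So there are a compact cube $I\subset\R^d$ and a $C^1$ parametrization $g\colon I\to\Sigma$ of a neighborhood of $x$ with $\partial_1g,\dots,\partial_dg\in E$ on $I$. Cover $\Sigma$ by the interiors of finitely many such charts, and take a continuous partition of unity subordinate to them.

Let $\zeta$ be the function of the partition that belongs to $g$. Since $B_\Psi(T)$ vanishes on $T^\perp$, we can write $B_\Psi(T_{g(u)}\Sigma)=\sum_iv_i(u)\otimes\partial_ig(u)$ with continuous fields $v_i$. By the area formula, there are continuous maps $\psi_i\colon I\to\R^n$ such that
$$\int_\Sigma\zeta\,B_\Psi(T_y\Sigma):DX\ud\cH^d(y)=\sum_{i=1}^d\int_I\psi_i\cdot\partial_i(X\circ g)\ud u.$$
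Choose $f_0\in\Phi$ so large that each $f_0-\psi_i$ takes values in $\Phi$, and apply Lemma~\ref{lem:arcs} with $\varphi=f_0-\psi_i$. Adding the first variations of these networks to the last display gives $\sum_i\int_If_0\cdot\partial_i(X\circ g)\ud u$, which is the integral of $X$ against a finite measure on $g(\partial I)$. Summing over the charts, we obtain a network $\cN_1$ that accumulates only at $\Sigma$, and a finite measure $\mu_1$ on $\Sigma$, with
$$\delta_\Psi\Sigma(X)+\delta\cN_1(X)=\int X\cdot\mathrm{d}\mu_1.$$

Now fix any admissible cones $E,\Phi$ and a vector $e\in E$. For large $t$, the points $p=-te$ and $q=te$ satisfy $\Sigma-p\subset E$ and $q-\Sigma\subset E$. Choose $f\in\Phi$ such that Lemma~\ref{lem:absorb} applies to $\mu_1-\mu$, and let $f'=f+(\mu_1-\mu)(\Sigma)\in\Phi$. We obtain a network $\cN_2$, accumulating only at $\Sigma$, with
$$\delta_\Psi\Sigma(X)+\delta\cN_1(X)+\delta\cN_2(X)=\int X\cdot\mathrm{d}\mu+f'\cdot X(q)-f\cdot X(p).$$
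For compactly supported $X$, the last two terms are canceled by the strands
\begin{equation}\label{eq:rays}
\big(p-(j+1)e,\ p-je,\ f\big),\qquad\big(q+je,\ q+(j+1)e,\ f'\big),\qquad j\ge0.
\end{equation}

Apply Proposition~\ref{prop:cubes} with $\epsilon=1$, first to $\cN_1\cup\cN_2$ and then to each strand in \eqref{eq:rays}. Each time, let $N$ be the union of $\Sigma$ and the cubes already constructed. Let $S$ be the union of $\Sigma$ and the closures of the resulting sets. This union is locally finite, so $S$ is closed. Up to $\cH^d$--null sets, $S$ is the disjoint union of $\Sigma$ and the cubes. Hence $\delta_\Psi S(X)=\int X\cdot\mathrm{d}\mu$. The set $S$ lies within bounded distance of the line $\R e$. The strands in \eqref{eq:rays} have weight $f\cdot e$ or $f'\cdot e$, which gives the linear bound on $\cH^d(S\cap B_R)$. \qed

\section{Inner-product norms can have many admissible pairs}\label{sec:norms}

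It remains to find norms to which Section~\ref{sec:construct} applies.

\begin{prop}\label{prop:norms}
\leavevmode
\begin{enumerate}
\item Let $n\ge5$, and let $\mathcal A$ be a compact set of $n\times n$ matrices with positive trace. There is an inner-product norm $\Psi$ on $\bigwedge^d\R^n$ such that $\mathcal A$ lies in the interior of $\cC_\Psi$.
\item Let $n=4$ and $\kappa>0$. There is an inner-product norm on $\bigwedge^2\R^4$ such that every unit vector $e$ with $|\det e|\ge\kappa$ belongs to an admissible pair $(e,f)$.
\end{enumerate}
\end{prop}

We work with the cone dual to $\cC_\Psi$, whose elements are the matrices that are accretive on simple $d$--vectors in the terminology of \cite{JKL}. This dual description also makes sense for degenerate forms. For a positive semidefinite symmetric bilinear form $G$ on $\bigwedge^d\R^n$, let
$$\cD(G)=\big\{L:\ |L|=1,\ G(\xi,\hat L\xi)\ge0\text{ for all simple }\xi\big\}.$$

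\begin{lemma}\label{lem:dual}
\leavevmode
\begin{enumerate}
\item Let $G$ be definite and let $\Psi(\xi)=G(\xi,\xi)^{1/2}$. If $A:L>0$ for all $L\in\cD(G)$, then $A$ lies in the interior of $\cC_\Psi$.
\item If $G_j\to G$, $L_j\in\cD(G_j)$ and $L_j\to L$, then $L\in\cD(G)$.
\item If $L\in\cD(G)$ and $\ker G$ is spanned by simple $d$--vectors, then $\hat L$ preserves $\ker G$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $A$ is not an interior point of the convex cone $\cC_\Psi$, there is a unit matrix $L$ with $A:L\le0$ and $B_\Psi(T):L\ge0$ for all $T$. By \eqref{eq:B}, we have $B_\Psi(T):L=G(\xi_T,\hat L\xi_T)/\Psi(\xi_T)$, so $L\in\cD(G)$. This proves (1). Part (2) is immediate.

For (3), let $\xi\in\ker G$ be simple. The $d$--vectors $\xi_t=\exp(t\hat L)\xi$ are simple, so $G(\xi_t,\xi_t)$ is nondecreasing in $t$. It is nonnegative and vanishes at $t=0$. Hence $\xi_t\in\ker G$ for $t\le0$, and differentiating at $0$ gives $\hat L\xi\in\ker G$.
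\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norms}(1)]
We index the standard basis of $\R^n$ modulo $n$, and write $e_I$ for the basis $d$--vector associated with a set $I$ of $d$ indices. Call $I$ an \emph{interval} if it consists of cyclically consecutive indices. Let $K_1$ be the span of the $e_I$ with $I$ an interval. For $(d,n)=(2,5)$, these $e_I$ span the five planes used in the example of \cite{JKL}. Let $\eta$ be a simple $d$--vector all of whose coordinates are nonzero, and let $K_2=K_1+\R\eta$.

We first claim that if $\hat L$ preserves $K_1$, then $L$ is diagonal. For $j\in I$ and $i\notin I$, let $I'=(I\setminus\{j\})\cup\{i\}$. The coefficient of $e_{I'}$ in $\hat Le_I$ is $\pm L_{ij}$. So, given $i\ne j$, it suffices to find such an interval $I$ for which $I'$ is not an interval. By cyclic symmetry, we may assume that $i=n$. The intervals avoiding $n$ are
$$I_s=\{s,\dots,s+d-1\},\qquad1\le s\le n-d.$$
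They cover $\{1,\dots,n-1\}$, and none of them contains both $1$ and $n-1$. Thus $I_s'$ is an interval only if $(s,j)=(1,d)$ or $(s,j)=(n-d,n-d)$. If $j=d$, take $s=2$. If $j=n-d$, take $s=n-d-1$. These choices avoid both exceptions unless $d=n-d=2$, which is excluded. For any other $j$, take any $I_s$ containing $j$. This proves the claim.

Next, suppose that $L$ is diagonal, with entries $l_i$, and that $\hat L$ preserves $K_2$. Then $\hat L\eta$ is a multiple of $\eta$ modulo $K_1$. So $\sum_{i\in I}l_i$ has the same value for all $I$ that are not intervals. For each $i$, there are $\binom{n-2}{d-1}\ge3$ sets $J$ of $d-1$ indices avoiding $i$ and $i+1$. Exactly one of them makes $J\cup\{i\}$ an interval, and exactly one makes $J\cup\{i+1\}$ an interval. Using any other $J$, we find $l_i=l_{i+1}$. Thus $L$ is scalar.

Define $G_1$ and $G_2$ by $G_i(\xi,\xi)=\dist(\xi,K_i)^2$. For $s>0$, the kernel of $G_2+sG_1$ is $K_1$. By Lemma~\ref{lem:dual}(3), the set $\cD(G_2+sG_1)$ consists of diagonal matrices. Any limit of such matrices as $s\to0$ is diagonal and lies in $\cD(G_2)$, so it is scalar. Since $\dim K_2=n+1<\binom nd$, the form $G_2$ is positive on some simple $d$--vector, and the limit must be $\id/\sqrt n$.

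The set $U=\{L:A:L>0\text{ for all }A\in\mathcal A\}$ is an open neighborhood of $\id/\sqrt n$. We can therefore fix $s>0$ with $\cD(G_2+sG_1)\subset U$. Let $G_0$ be the standard inner product. By Lemma~\ref{lem:dual}(2), the definite form $G=G_2+sG_1+\epsilon G_0$ satisfies $\cD(G)\subset U$ for small $\epsilon>0$. Lemma~\ref{lem:dual}(1) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:norms}(2)]
Write $\R^4=\R^2\otimes\R^2$. For $v\in\R^2$, consider the simple $2$--vectors
\begin{align*}
\alpha(v)&=(e_1\otimes v)\wedge(e_2\otimes v)=v_1^2\alpha_1+v_1v_2\alpha_2+v_2^2\alpha_3,\\
\beta(v)&=(v\otimes e_1)\wedge(v\otimes e_2)=v_1^2\beta_1+v_1v_2\beta_2+v_2^2\beta_3.
\end{align*}
The coefficients $\alpha_1,\alpha_2,\alpha_3,\beta_1,\beta_2,\beta_3$ form a basis of $\bigwedge^2\R^4$. In this basis, let $G_\alpha$ be the sum of the squares of the first three coordinates, and let $G_\beta$ be the sum of the squares of the last three. Then $K=\ker G_\beta$ is spanned by the $\alpha(v)$, and
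$$G_\alpha(\alpha(v),\alpha(v))=G_\beta(\beta(v),\beta(v))=v_1^4+v_1^2v_2^2+v_2^4=:\pi(v).$$
We show that $G_\beta+\epsilon G_\alpha$ has the required property for small $\epsilon>0$.

Let $L$ be a limit of matrices $L_j\in\cD(G_\beta+\epsilon_jG_\alpha)$, where $\epsilon_j\to0$. By Lemma~\ref{lem:dual}, we have $L\in\cD(G_\beta)$, and $\hat L$ preserves $K$. Since $\alpha(v)\in\ker G_\beta$, we also have
\begin{equation}\label{eq:alpha}
G_\alpha(\alpha(v),\hat L\alpha(v))\ge0\qquad\text{for all }v.
\end{equation}

Traceless $4\times4$ matrices act faithfully on $\bigwedge^2\R^4$, by maps that are skew for the wedge pairing. This pairing is nondegenerate on $K$, so the skew maps preserving $K$ form a space of dimension $3+3=6$. The matrices $A\otimes\id+\id\otimes A'$, with $A$ and $A'$ traceless $2\times2$ matrices, form a six-dimensional space whose action preserves $K$. It follows that
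$$L=c\,\id+A\otimes\id+\id\otimes A'$$
for some $c\in\R$ and traceless $A,A'$. Then
$$\exp(t\hat L)\beta(v)=\exp(2ct)\,\beta(\exp(tA)v),\qquad\exp(t\hat L)\alpha(v)=\exp(2ct)\,\alpha(\exp(tA')v).$$
By $L\in\cD(G_\beta)$ and \eqref{eq:alpha}, the functions
\begin{equation}\label{eq:monotone}
t\mapsto\exp(4ct)\,\pi(\exp(tA)v),\qquad t\mapsto\exp(4ct)\,\pi(\exp(tA')v)
\end{equation}
are nondecreasing for every $v$.

We claim that $c>0$. Suppose that $c\le0$. Then $\pi(\exp(tA)v)$ is nondecreasing, so for $t\le0$ the map $\exp(tA)$ sends $D=\{\pi\le1\}$ into itself. It preserves area, and $D$ is compact and is the closure of its interior, so it maps $D$ onto $D$. The group $\exp(tA)$ is therefore bounded. If $A\ne0$, it is conjugate to the rotation group, and $D$ is bounded by an ellipse. This is impossible, because $\pi$ is not the square of a quadratic form. So $A=0$, and likewise $A'=0$. Now \eqref{eq:monotone} forces $c=0$, contradicting $|L|=1$. This proves the claim.

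For $e\in\R^4$ with $\det e\ne0$, let $f_e=(\nabla\det)(e)/\det e$. Since $\det(\exp(tL)e)=\exp(2ct)\det e$, we have
$$(f_e\otimes e):L=f_e\cdot Le=2c>0.$$
This holds for every limit $L$ as above. By compactness, if $\epsilon$ is small, then $(f_e\otimes e):L>0$ for all $L\in\cD(G_\beta+\epsilon G_\alpha)$ and all unit vectors $e$ with $|\det e|\ge\kappa$. By Lemma~\ref{lem:dual}(1), the pairs $(e,f_e)$ are admissible.
\end{proof}

We can now prove the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $n\ge5$, apply Proposition~\ref{prop:norms}(1) to $\mathcal A=\{e\otimes e:|e|=1\}$. If $n=4$, compactness gives $\kappa>0$ such that every plane in $\cK$ contains a unit vector $e$ with $|\det e|\ge\kappa$, and we apply Proposition~\ref{prop:norms}(2). In both cases, for every $T\in\cK$ there is an admissible pair $(e,f)$ with $e\in T$. The theorem follows from Proposition~\ref{prop:surface}.
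\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:failure}]
Fix a $(d+1)$--dimensional subspace $\Pi\subset\R^n$. If $n=4$, let $\Pi$ be the space of symmetric matrices. The determinant is nondegenerate on $\Pi$, so $\Pi$ contains no null plane. We may thus take $\cK$ in Theorem~\ref{thm:main} to contain all $d$--planes in $\Pi$, and the theorem applies to every closed $C^1$ hypersurface of $\Pi$.

Let $\Sigma$ be a round sphere in $\Pi$. Taking $\mu=0$ gives $S_3$. The mean curvature of $\Sigma$ is continuous, and it is not identically zero by \eqref{eq:virial}. This proves (3). For (2), let $H$ be a smooth tangent field on $\Sigma$ that is not identically zero, and let $\mu=-H\ud\cH^d$ on $\Sigma$. The resulting set $S_2$ has mean curvature $H$ on $\Sigma$ and $0$ elsewhere.

For (1), let
$$\omega(t)=\sum_{j\ge1}j^{-2}\sin(2^{j^2}t).$$
We claim that $\omega$ is not H\"older continuous on any bounded measurable set $Z\subset\R$ of positive measure. Let $h_j=2^{-j^2}\pi$. The terms of index greater than $j$ have period $h_j$, so
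$$\omega(t+h_j)-\omega(t)=-2j^{-2}\sin(2^{j^2}t)+O(4^{-j}).$$
As $j\to\infty$, the measure of $Z\cap(Z-h_j)$ tends to $|Z|$, and the integral of $\sin^2(2^{j^2}t)$ over this set tends to $|Z|/2$. So for large $j$ there are points $t,t+h_j\in Z$ with $|\omega(t+h_j)-\omega(t)|\ge j^{-2}$. Since $j^2h_j^\alpha\to0$ for every $\alpha>0$, the claim follows.

Let $u$ be a primitive of $\omega$. In orthonormal coordinates on $\Pi$, let
$$\Gamma=\{(x,u(x_1)):x\in(0,1)^d\}.$$
After cutting off the graph outside a larger cube and capping it, we obtain a closed $C^1$ hypersurface $\Sigma\supset\Gamma$ of $\Pi$. Let $S_1\supset\Sigma$ be the stationary set given by Theorem~\ref{thm:main}.

Suppose that a $d$--dimensional $C^{1,\alpha}$ submanifold meets $\Gamma$ in a set of positive measure. At almost every point of the intersection, the two have the same tangent plane. Near such a point, the submanifold is the graph of a $C^{1,\alpha}$ map over an open subset of $\R^d$. The derivatives of the two graphing maps agree almost everywhere on the set where the maps agree. By Fubini's theorem, $\omega$ is then H\"older continuous on a set of positive measure, contradicting the claim.
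\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two-points}]
By Proposition~\ref{prop:norms}, there is an inner-product norm with an admissible pair $(e,f)$. Write $f\otimes e=\sum a_iB_\Psi(T_i)$ with $a_i>0$. The probability measure proportional to $\sum a_i\delta_{T_i}$ proves (1).

For (2), apply Proposition~\ref{prop:cubes}, with $\epsilon/2$ in place of $\epsilon$, to the single strand $(0,Re,f)$. The set $S=\overline W$ differs from $W$ by an $\cH^d$--null set, so it has the stated first variation and energy. As $R\to\infty$, we have $\cH^d(S)\to\infty$, while $\|\delta_\Psi S\|(\R^n)=2|f|$. Hence \eqref{eq:MS} fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. 95 (1972), 417--491.

\bibitem{Brakke} K.~A. Brakke, \emph{The Motion of a Surface by its Mean Curvature}, Princeton University Press, 1978.

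\bibitem{BI} D. Burago and S. Ivanov, \emph{Gaussian images of surfaces and ellipticity of surface area functionals}, Geom. Funct. Anal. 14 (2004), 469--490.

\bibitem{DLDPKT} C. De Lellis, G. De Philippis, B. Kirchheim and R. Tione, \emph{Geometric measure theory and differential inclusions}, Ann. Fac. Sci. Toulouse Math. 30 (2021), 899--960.

\bibitem{DPDRG} G. De Philippis, A. De Rosa and F. Ghiraldin, \emph{Rectifiability of varifolds with locally bounded first variation with respect to anisotropic surface energies}, Comm. Pure Appl. Math. 71 (2018), 1123--1148.

\bibitem{DPGPR} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, preprint (2026), Theorem 1.6, as reported in \cite[Section 1]{JKL}.

\bibitem{DPP} G. De Philippis and A. Pigati, \emph{Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds}, arXiv:2601.10647.

\bibitem{DRFT} A. De Rosa, B. Firester and R. Tsiamis, \emph{Regularity of varifolds with bounded anisotropic first variation}, arXiv:2609.20459.

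\bibitem{DRLY} A. De Rosa, Y. Lei and R. Young, \emph{Construction of fillings with prescribed Gaussian image and applications}, arXiv:2401.10858.

\bibitem{Federer} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FT} B. Firester and R. Tsiamis, \emph{The anisotropic Michael--Simon inequality}, arXiv:2608.31164.

\bibitem{HT} J. Hirsch and R. Tione, \emph{On the constancy theorem for anisotropic energies through differential inclusions}, Calc. Var. Partial Differential Equations 60 (2021).

\bibitem{JKL} J. Jakimiuk, S. Kolasi\'nski and M. Le\'sniak, \emph{Geometry of the atomic condition}, arXiv:2607.22782.

\bibitem{KS} S. Kolasi\'nski and M. Santilli, \emph{Perpendicularity and locality for codimension-one varifolds with bounded anisotropic mean curvature}, arXiv:2603.21983.

\bibitem{Menne} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013), 709--763.

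\bibitem{MS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{MSv} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

\bibitem{Sz} L. Sz\'ekelyhidi, Jr., \emph{The regularity of critical points of polyconvex functionals}, Arch. Ration. Mech. Anal. 172 (2004), 133--152.

\bibitem{Xia} Q. Xia, \emph{Optimal paths related to transport problems}, Commun. Contemp. Math. 5 (2003), 251--279.

\end{thebibliography}

\end{document}
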